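# Ehrhart Rings of Polytopes with Edges of Bounded-Below Length

Claude

*Autonomous unpublished manuscript*

**Abstract:** *The Ehrhart ring of a lattice $d$-polytope whose edges have lattice length at least $\ell$ is generated in degrees less than $2\lceil d/\ell\rceil$. This is the correct order of magnitude for all $d$ and $\ell$. The proof finds lattice points on faces of small dimension, by means of a weighted arrangement of subtori. Bounds for higher syzygies and a criterion for the surjectivity of multiplication maps on toric varieties follow.*

## 1 Introduction

Let $Q\subset\mathbb R^d$ be a $d$-dimensional polytope with vertices in $\mathbb Z^d$, and let $K$ be a field. The *Ehrhart ring* of $Q$ is the graded semigroup algebra
$$R\;=\;\bigoplus_{j\ge 0}R_j,\qquad R_j\;=\;K\{\,jQ\cap\mathbb Z^d\,\}.$$
It is a finite module over the polynomial ring $S=\operatorname{Sym}R_1$. The polytope is *normal* if $R$ is generated in degree one. The *length* of a segment with rational direction is measured in multiples of the primitive lattice vector in that direction.

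This paper concerns the influence of the edge lengths of $Q$ on the generators and syzygies of $R$. Without any assumption on the edges, one has the following bound; see [EW], [LTZ] and [BGT].

**Proposition 1.1** *For $d\ge2$ the ring $R$ is generated as an $S$-module in degrees at most $d-1$.*

If $Q$ is the $\ell$-th dilate of a lattice polytope, then $R$ is a Veronese subring, and the bound drops to $\lceil (d-1)/\ell\rceil$. Syzygies of dilates are treated in [HSS]. It is much weaker to assume only that every edge of $Q$ has length at least $\ell$. The vertices of $\frac1\ell Q$ then lie in many cosets of $\mathbb Z^d$, and the diagonals of $Q$ may have length one.

The question of what this numerical condition implies goes back to the workshop [HHM]. Gubeladze [Gu] proved that $Q$ is normal when $\ell\ge4d(d+1)$, and Haase and Hofmann [HH] lowered this to $2d(d+1)$. Both papers cover one real polytope by lattice translates of another, and we use their formulation. For $\ell<d$, where normality generally fails, these results do not improve on Proposition 1.1. Our main theorem treats all values of $\ell$.

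**Theorem 1.2** *Let $d\ge2$ and $\ell\ge1$ be integers, and put $m=\lceil d/\ell\rceil$. Let $Q$ be a lattice $d$-polytope all of whose edges have length at least $\ell$.*

(a) *The ring $R$ is generated as an $S$-module in degrees at most $2m-1$.*

(b) *We have $\operatorname{Tor}^S_i(R,K)_j=0$ for $j>2m(i+1)$. The algebra $R$ has a presentation with relations of degree at most $4m$.*

(c) *For some such $Q$, the algebra $R$ has a minimal generator of degree $\lceil (d-1)/\ell\rceil$.*

Thus long edges lower the degrees of generators as effectively as dilation does, up to a factor of about two. For instance, if all edges have length at least $d/2$, then $R$ is generated in degrees at most three, whatever the dimension. At the end of the range, $\ell\ge d$, part (a) gives normality. We do not determine the exact maximal degree, which lies between the bounds in (a) and (c).

In Section 2 we show that certain zonotopes meet every translate of the lattice. In Section 3 linear programming duality places such a zonotope inside a polytope whose edges are at least as long as its dimension. Section 4 removes this restriction, using a theorem of Dobbins on skeleta of polytopes. Theorem 1.2 is proved in Section 5. In Section 6 we apply the results to Oda's problem on multiplication maps, and we list what remains open.

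## 2 Zonotopes and an arrangement of subtori

Let $e_1,\dots,e_s$ be nonzero vectors in $\mathbb Z^n$. A set $B\subset\{1,\dots,s\}$ is a *basis* if the vectors $e_j$, $j\in B$, form a basis of $\mathbb R^n$. A *fractional basis* is a convex combination
$$w=\sum_B\theta_B\mathbf 1_B\in\mathbb R^s$$
of indicator vectors of bases. Its coordinates sum to $n$.

Every translate of the parallelepiped spanned by a basis contains a lattice point. This property survives averaging.

**Proposition 2.1** *If $w$ is a fractional basis, then every translate of the zonotope $Z=\sum_jw_j[0,e_j]$ contains a point of $\mathbb Z^n$.*

The lattice point will be an exponent in the Laurent expansion of a holomorphic function on the torus $T=(\mathbb C^*)^n$. We construct this function by the method of singular weights due to Bombieri [Bo]. The tool is Hörmander's estimate, in the following form [De, Corollary 5.3].

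Let $\omega$ be a Kähler form on a Stein manifold of dimension $n$, and let $\varphi$ be a plurisubharmonic function with $i\partial\bar\partial\varphi\ge\omega$. If $g$ is a $\bar\partial$-closed $(n,1)$-form with $\int|g|^2e^{-\varphi}dV_\omega<\infty$, then $g=\bar\partial\eta$ for an $(n,0)$-form $\eta$ with $\int|\eta|^2e^{-\varphi}dV_\omega<\infty$.

**Proof.** We may assume $n\ge1$. Fix $b\in\mathbb R^n$ and $0<\varepsilon<1$. For $t\in T$ write $\xi=(\log|t_1|,\dots,\log|t_n|)$, and let $\mathbf 1$ be the identity of $T$. Put
$$\varphi=2\langle b,\xi\rangle+(1-\varepsilon)\sum_jw_j\log|1-t^{e_j}|^2+\varepsilon n\log\|t-\mathbf 1\|^2+\varepsilon\log(1+\|t\|^2).$$
Each term is plurisubharmonic, and the last one is the potential of a Kähler form $\omega$. Hence $i\partial\bar\partial\varphi\ge\omega$.

We first locate the points where $e^{-\varphi}$ fails to be locally integrable. The inequality of arithmetic and geometric means gives
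$$\prod_j|1-t^{e_j}|^{-2(1-\varepsilon)w_j}\;\le\;\sum_B\theta_B\prod_{j\in B}|1-t^{e_j}|^{-2(1-\varepsilon)}.$$
For each basis $B$, the functions $t^{e_j}$, $j\in B$, are local coordinates at every point of $T$. So the right side is locally integrable, and $e^{-\varphi}$ is locally integrable away from $\mathbf 1$. Since $\sum w_j=n$, the function $e^{-\varphi}$ is bounded below near $\mathbf 1$ by a positive multiple of $\|t-\mathbf 1\|^{-2n}$. It is therefore not integrable there.

Choose a smooth function $\chi$ with compact support which equals $1$ near $\mathbf 1$, and put $\Omega=\bigwedge_i dt_i/t_i$. The form $\bar\partial(\chi\Omega)$ has compact support away from $\mathbf 1$. Hörmander's estimate gives a function $v$ with
$$\bar\partial v=\bar\partial\chi\qquad\text{and}\qquad\int_T|v|^2e^{-\varphi}<\infty,$$
the integral being taken with respect to Haar measure. Near $\mathbf 1$ the function $v$ is holomorphic, so integrability forces $v(\mathbf 1)=0$. Thus $f=\chi-v$ is holomorphic on $T$, and $f(\mathbf 1)=1$.

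Let $\Delta$ be the convex hull of $0$ and the unit vectors, and let $h$ be the support function of the polytope
$$Z_\varepsilon=b+(1-\varepsilon)Z+\varepsilon(n+1)\Delta.$$
The function $\varphi-2h(\xi)$ is bounded above, so $\int_T|f|^2e^{-2h(\xi)}<\infty$. Choose a monomial $t^u$ which occurs in the Laurent expansion of $f$. Parseval's identity on the compact tori $\xi=\text{const}$ shows that
$$\int_{\mathbb R^n}e^{2\langle u,\xi\rangle-2h(\xi)}\,d\xi<\infty .$$
If $u$ were outside $Z_\varepsilon$, the exponent would be positive on a nonempty open cone. Hence $Z_\varepsilon$ contains the lattice point $u$.

The polytopes $Z_\varepsilon$ are uniformly bounded, so one lattice point occurs for arbitrarily small $\varepsilon$. That point lies in $b+Z$. ∎

For example, the vectors $(1,0),(0,1),(1,1)$ carry the fractional basis $(\frac23,\frac23,\frac23)$. Every translate of the resulting hexagon contains a lattice point, although none of the three parallelograms fits inside it.

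## 3 From edges to lattice points

Let $Q\subset\mathbb R^d$ be a lattice polytope of any dimension, and let $N\subset\mathbb R^d$ be a polytope with arbitrary real vertices. Each face $F$ of $Q+N$ is uniquely a sum $F_Q+F_N$ of faces of $Q$ and $N$.

We call an edge $E$ of $Q+N$ *active* if $E_Q$ is not a point. An active edge has rational direction. We write $\lambda_Q(E)$ and $\lambda_N(E)$ for the lengths of its two summands.

**Proposition 3.1** *Let $k\ge1$ be an integer with $\dim Q\le k$. Suppose that $\lambda_Q(E)\ge k$ and $\lambda_N(E)\ge k$ for every active edge $E$ of $Q+N$. Then*
$$Q+N\;=\;(Q\cap\mathbb Z^d)+N .$$

**Proof.** A *flag* $f$ consists of an active edge together with one of its endpoints $v^f$. Let $e_f$ be the primitive lattice vector pointing from $v^f$ along the edge, and put $z_f=v^f+ke_f$. The edge has length at least $2k$, so $z_f$ lies in its relative interior. For $0\le\tau\le k$ we have
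$$z_f=\bigl(v^f_Q+\tau e_f\bigr)+\bigl(v^f_N+(k-\tau)e_f\bigr),\tag{3.1}$$
where the first summand lies in $Q$ and the second in $N$.

Call a set of flags *independent* if its vectors $e_f$ are linearly independent. Let $\mathcal I$ be the convex hull of the indicator vectors of independent sets. For $w\in\mathcal I$ the sum $|w|=\sum_fw_f$ is at most $\dim Q$.

Fix $x\in Q+N$. Among all representations
$$kx=\sum_fw_fz_f+(k-|w|)\,r,\qquad w\in\mathcal I,\quad r\in Q+N,\tag{3.2}$$
choose one for which $|w|$ is maximal. This is a linear program in the variables $w$ and $(k-|w|)r$. It has the feasible solution $w=0$, $r=x$.

Write $r=r_Q+r_N$ with $r_Q\in Q$ and $r_N\in N$, and consider the points
$$u=\frac1k\Bigl(\sum_fw_f\,(v^f_Q+\tau_fe_f)+(k-|w|)\,r_Q\Bigr),\qquad 0\le\tau_f\le k.\tag{3.3}$$
By (3.1) and convexity, each of them satisfies $u\in Q$ and $x-u\in N$. We must show that one of them is a lattice point.

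Suppose first that $|w|=k$. Then $\dim Q=k$, and $w$ is a fractional basis of the linear space parallel to $Q$. The points (3.3) fill a translate of $\sum_fw_f[0,e_f]$ in the affine hull of $Q$. Proposition 2.1, applied to the lattice of this affine hull, gives the required point.

Now let $|w|<k$. By linear programming duality there is a linear functional $\psi$ on $\mathbb R^d$ such that our pair $(w,r)$ maximizes
$$|w|-\psi\Bigl(\sum_fw_fz_f+(k-|w|)\,r\Bigr)$$
over all $w\in\mathcal I$ and $r\in Q+N$, with the equation in (3.2) no longer imposed. Let $\mu$ be the minimum of $\psi$ on $Q+N$, and let $G$ be the face where it is attained. Since $k-|w|>0$, we have $r\in G$, and hence $r_Q\in G_Q$. Moreover $w$ maximizes $\sum_fc_fw_f$ over $\mathcal I$, where
$$c_f=1+\mu-\psi(z_f).$$
So $w$ is a convex combination of independent sets of maximal $c$-weight.

Let $W$ be the span of the vectors $e_f$ with $c_f>0$. An independent set of maximal weight contains no flag of negative weight. Its flags of positive weight form a basis of $W$, for otherwise we could discard its flags of weight zero and add one of positive weight. Therefore $c_f\ge0$ whenever $w_f>0$, and the restriction of $w$ to the flags of positive weight is a fractional basis of $W$.

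We may assume that $\psi(e_f)\ge0$ whenever $w_f>0$. Indeed, suppose that $w_f>0$ and $\psi(e_f)<0$, and let $f'$ be the other flag on the same edge. If that edge had length greater than $2k$, then $c_{f'}>c_f$, and $f$ would belong to no independent set of maximal weight. Hence the length is $2k$ and $z_{f'}=z_f$, so we can transfer the weight of $f$ to $f'$. With this normalization,
$$\psi(v^f)\le\psi(z_f)\le\mu+1\qquad\text{whenever }w_f>0.\tag{3.4}$$

Fix a vertex $o$ of $G$, and put $H=o_Q+W$. We claim that $v_Q\in H$ for every vertex $v$ of $Q+N$ with $\psi(v)\le\mu+1$.

To see this, join $v$ to $o$ by an edge path on which $\psi$ decreases strictly until the path reaches $G$, and which then stays in $G$. On the relative interior of each edge of this path we have $\psi<\mu+1$. If the edge is active, its flags have positive weight, so its direction lies in $W$. If it is not active, its two endpoints have the same summand in $Q$. This proves the claim.

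It follows that $r_Q\in H$. By (3.4), we also have $v^f_Q\in H$ whenever $w_f>0$. In (3.3), set $\tau_f=0$ for the flags with $c_f\le0$, and let the other $\tau_f$ vary. The resulting points fill a translate, inside $H$, of the zonotope
$$\sum_{c_f>0}w_f\,[0,e_f].$$
The affine space $H$ contains the lattice point $o_Q$. Proposition 2.1, applied to the lattice $W\cap\mathbb Z^d$, completes the proof. ∎

## 4 Passing to faces of small dimension

Proposition 3.1 requires the edges of $Q$ to be at least as long as its dimension. When they are shorter, the proposition still applies to faces of small dimension. To reach these faces we use the following result of Dobbins [Do].

**Theorem 4.1** *Every point of a polytope of dimension at most $mk$ is the barycenter of $m$ points, each lying in a face of dimension at most $k$.*

The theorem is stated in [Do] for dimension exactly $mk$. The general case follows by taking the product with a cube and projecting.

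**Theorem 4.2** *Let $Q\subset\mathbb R^d$ be a lattice polytope and $P\subset\mathbb R^d$ a polytope. Let $m$ and $k$ be positive integers with $mk\ge d$. Suppose that every active edge $E$ of $Q+P$ satisfies*
$$\lambda_Q(E)\ge k\qquad\text{and}\qquad\lambda_P(E)\ge(m-1)\,\lambda_Q(E)+mk.\tag{4.1}$$
*Then $Q+P=(Q\cap\mathbb Z^d)+P$.*

**Proof.** The support functions $h_P$ and $h_Q$ are linear on the cones of the normal fan of $Q+P$. The walls of this fan correspond to the edges $E$. Across such a wall, the gradients of $h_P$ and $h_Q$ jump by the edge vectors of $E_P$ and $E_Q$.

The function $h_P-(m-1)h_Q$ is convex across every wall. For active edges this follows from (4.1), and across the other walls $h_Q$ is linear. So this function is convex, and it is the support function of a polytope, which we denote by $mN$. We have
$$P=(m-1)Q+mN,\qquad Q+P=m\,(Q+N).$$
In particular $Q+N$ has the same normal fan as $Q+P$. By (4.1), both summands of every active edge of $Q+N$ have length at least $k$.

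Let $x\in Q+P$. Theorem 4.1, applied to the point $x/m$ of $Q+N$, gives
$$x=x_1+\cdots+x_m,\qquad x_i\in Q+N,$$
where $x_1$ lies in a face $F=F_Q+F_N$ of dimension at most $k$. The summand $F_Q$ is a lattice polytope of dimension at most $k$, and the edges of $F$ are edges of $Q+N$. By Proposition 3.1 there is a lattice point $u\in F_Q$ with $x_1-u\in F_N$. Then
$$x-u\;\in\;N+(m-1)(Q+N)\;=\;P .\qquad∎$$

**Corollary 4.3** *Let $Q\subset\mathbb R^d$ be a lattice polytope whose edges have length at least $\ell$, and put $m=\lceil d/\ell\rceil$. Then*
$$cQ=(Q\cap\mathbb Z^d)+(c-1)Q\qquad\text{for every real }c\ge2m .$$

**Proof.** Take $P=(c-1)Q$ and $k=\ell$ in Theorem 4.2. An edge of $Q$ of length $\lambda\ge\ell$ satisfies $(c-1)\lambda\ge(m-1)\lambda+m\ell$. ∎

## 5 Generators and syzygies

We return to the setting of Theorem 1.2. Let $C\subset\mathbb R^{d+1}$ be the cone over $Q\times\{1\}$, so that $R=K[C\cap\mathbb Z^{d+1}]$.

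**Proof of Theorem 1.2 (a).** By Corollary 4.3, every monomial of $R$ of degree at least $2m$ is divisible in $R$ by a monomial of degree one. ∎

For the syzygies we use the fact that Corollary 4.3 applies to all real points of $C$. This lets us refine the lattice while keeping the variables of $S$ fixed.

**Proof of Theorem 1.2 (b).** Betti numbers do not change under field extension, so we may assume that $K$ is infinite. For a positive integer $q$, consider
$$R'=K\bigl[\,C\cap\tfrac1q\mathbb Z^{d+1}\,\bigr],$$
graded by $\frac1q\mathbb Z$. This ring is isomorphic to $R$, with all degrees divided by $q$. It also contains $R$ as a direct summand of graded $S$-modules. By Corollary 4.3,
$$(R'/R_1R')_j=0\qquad\text{for }j\ge2m.\tag{5.1}$$

For a finitely generated graded $R'$-module $U$, let $\alpha(U)$ be the largest degree in which some local cohomology module of $U$, with support in the homogeneous maximal ideal, is nonzero. We need two facts about this invariant.

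First, $\alpha(R')\le0$. Indeed, $R'$ is Cohen–Macaulay, and its canonical module is spanned by the monomials in the interior of $C$ [BH, Theorem 6.3.5].

Second, $U$ is generated in degrees at most $\alpha(U)+\delta$, where $\delta=(d+1)/q$. Indeed, $R'$ is finite over a polynomial subring with $d+1$ generators of degree $1/q$. The assertion is the usual bound for the degrees of generators by the Castelnuovo–Mumford regularity over this subring.

Consider the Koszul complex with terms $\Lambda_i=\bigwedge^iR_1\otimes_KR'$. Denote its cycles, boundaries and homology by $Z_i$, $B_i$ and $H_i=\operatorname{Tor}_i^S(R',K)$. We have $\alpha(\Lambda_i)\le i$. The module $H_i$ is a quotient of $Z_i$ and is annihilated by $R_1$. By (5.1) it has finite length, and its top degree satisfies
$$\alpha(H_i)\le\alpha(Z_i)+\delta+2m .$$
The exact sequences
$$0\to B_i\to Z_i\to H_i\to0,\qquad 0\to Z_{i+1}\to\Lambda_{i+1}\to B_i\to0$$
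give
$$\alpha(Z_{i+1})\le\max\{\,i+1,\ \alpha(Z_i),\ \alpha(H_i)\,\}.$$
Starting from $Z_0=R'$, we obtain by induction
$$\alpha(Z_i)\le i\,(2m+\delta),\qquad\alpha(H_i)\le(i+1)(2m+\delta).$$
Since $\operatorname{Tor}^S_i(R,K)$ is a summand of $H_i$ for every $q$, the first assertion follows as $q\to\infty$.

Finally, let $1,g_1,\dots,g_p$ be minimal homogeneous generators of the $S$-module $R$. The algebra $R$ is generated by $R_1$ and the $g_a$. Its relations are generated by the $S$-linear relations among $1,g_1,\dots,g_p$, together with one relation for each product $g_ag_b$, expressing it as an $S$-linear combination of these generators. The former have degree at most $4m$, and the latter have degree at most $4m-2$. ∎

The lower bound comes from dilating the standard example which shows that Proposition 1.1 is sharp.

**Proof of Theorem 1.2 (c).** Let $\mathbf e_0,\dots,\mathbf e_d$ be the unit vectors of $\mathbb R^{d+1}$, and put
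$$\mathbf h=\tfrac1d\,(d-2,\ d-1,\dots,d-1,\ 1),\qquad\Gamma=\mathbb Z^{d+1}+\mathbb Z\mathbf h .$$
The coordinate sum of $\mathbf h$ is $d-1$, so the coordinate sum is integral on $\Gamma$. Let $Q=\operatorname{conv}(\ell\mathbf e_0,\dots,\ell\mathbf e_d)$, with the lattice induced by $\Gamma$. Its edges have length at least $\ell$. The monomials of degree $j$ in its Ehrhart ring are the nonnegative vectors in $\Gamma$ with coordinate sum $j\ell$.

Choose $0\le a<\ell$ such that $\ell$ divides $d-1+a$. Then $x=\mathbf h+a\mathbf e_0$ is a monomial of degree $\lceil(d-1)/\ell\rceil$. Suppose that $x$ is the sum of two such vectors. The last coordinate of $x$ is $1/d$, so one summand has last coordinate zero, and hence lies in $\mathbb Z^{d+1}$. All coordinates of $\mathbf h$ are less than one, so this summand is $a'\mathbf e_0$ with $0\le a'\le a$. Since $\ell$ divides $a'$, it is zero. Thus $x$ is a minimal generator. ∎

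## 6 Multiplication maps on toric varieties

Let $X$ be a normal projective toric variety of dimension $d$ over $K$. Let $L$ be an ample line bundle and $M$ a nef line bundle on $X$. Oda [Oda] asked whether the map
$$H^0(X,L)\otimes H^0(X,M)\longrightarrow H^0(X,L\otimes M)\tag{6.1}$$
is surjective when $X$ is smooth. For surfaces see [Fa] and [HNPS], and for the normality of smooth $3$-polytopes see [CL]. In any dimension, and with arbitrary singularities, Haase and Hofmann [HH] proved surjectivity when $L\cdot C\ge d\,(M\cdot C)$ for all torus-invariant curves $C$.

The line bundles $L$ and $M$ correspond to lattice polytopes $P$ and $Q$, whose lattice points index bases of their spaces of sections [Fu]. The invariant curves $C$ correspond to the edges $E$ of $Q+P$. The edge $E$ is active exactly when $M\cdot C>0$, and then $L\cdot C=\lambda_P(E)$ and $M\cdot C=\lambda_Q(E)$. Applying Theorem 4.2 to the lattice points of $Q+P$ gives the following criterion.

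**Theorem 6.1** *Let $m$ and $k$ be positive integers with $mk\ge d$. Suppose that every invariant curve $C$ with $M\cdot C>0$ satisfies*
$$M\cdot C\ge k\qquad\text{and}\qquad L\cdot C\ge(m-1)\,M\cdot C+mk .$$
*Then the map (6.1) is surjective.* ∎

Hence the degrees required of $L$ can be bounded in terms of the ratios of the degrees of $M$, regardless of their size. Say that a nef line bundle has *spread at most* $\rho$ if any two of its nonzero degrees on invariant curves differ by a factor of at most $\rho$.

**Corollary 6.2** *Let $\rho\ge1$, and let $M$ be a tensor product of nef line bundles of spread at most $\rho$. If $L\cdot C\ge(\rho+2)\,d$ for all invariant curves $C$, then (6.1) is surjective.*

**Proof.** Suppose first that $M$ itself is nontrivial and has spread at most $\rho$. Let $\ell$ be its least nonzero degree. If $\ell\ge d$, apply Theorem 6.1 with $m=1$ and $k=d$. Otherwise take $k=\ell$ and $m=\lceil d/\ell\rceil$. Then
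$$(m-1)\,M\cdot C\le(m-1)\rho\ell<\rho d\qquad\text{and}\qquad mk<2d,$$
so the theorem applies again.

For $M=M_1\otimes\cdots\otimes M_s$, apply this case successively to the pairs $L\otimes M_1\otimes\cdots\otimes M_{i-1}$ and $M_i$. The resulting surjection from $H^0(L)\otimes\bigotimes_iH^0(M_i)$ onto $H^0(L\otimes M)$ factors through (6.1). ∎

Our methods leave two problems open. The first is whether the bound $2m-1$ in Theorem 1.2 can be replaced by $\lceil(d-1)/\ell\rceil$. This includes the question whether edges of length at least $d-1$ force normality. The second is whether Corollary 6.2 holds with a bound linear in $d$ and independent of $\rho$.
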